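\documentclass{article}
\usepackage{amsmath,amssymb,amsthm,esint}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\bS}{\mathbb S}
\newcommand{\bV}{\mathbb V}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\DIV}{div}

\title{On the exact Sobolev regularity and the approximation of power law fluids}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the Sobolev regularity of the $p$-Stokes system in every dimension and for every $p\in(1,\infty)$. For Lipschitz forcing, the field $|\eps(u)|^{(p-2)/2}\eps(u)$ belongs to $H^s$, up to a smooth no-slip boundary, for all $s<s_p=(1+\min\{p,p'\})/2$. In the interior the exponent $s_p$ is attained in the Nikolskii scale, and for $p\neq2$ it cannot be improved. The proof rests on an extension of the Stroock--Varopoulos inequality to operators of order larger than two. As a consequence, divergence-free finite elements of degree at least two converge in a channel with every order below $s_p$. For $p>2$ no polynomial degree gives an order above $s_p$.
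\end{abstract}

\section{Introduction}

The slow steady flow of a power law fluid is described by
\begin{equation}\label{eq:pStokes}
\begin{cases}
-\DIV\big(|\eps(u)|^{p-2}\eps(u)\big)+\nabla\pi=F&\text{in }\Omega,\\
\DIV u=0&\text{in }\Omega,\\
u=0&\text{on }\partial\Omega,
\end{cases}
\end{equation}
where $\eps(u)$ is the symmetric gradient. We let $p\in(1,\infty)\setminus\{2\}$, $n\ge2$ and $F\in W^{1,\infty}(\Omega)$. The domain $\Omega$ is either a bounded $C^\infty$ domain in $\R^n$ or the periodic channel $\mathbb T^{n-1}\times(0,1)$. Smagorinsky's eddy viscosity corresponds to $p=3$, and Glen's law for ice to $p=4/3$.

Energies and discretization errors for \eqref{eq:pStokes} are measured through the field $V=|\eps(u)|^{(p-2)/2}\eps(u)$. Set
\[
q=\min\{p,p'\}\in(1,2),\qquad s_p=\frac{1+q}2\in\Big(1,\frac32\Big).
\]
Our main results, Theorems~\ref{thm:int} and \ref{thm:glob}, state that
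\begin{equation}\label{eq:main}
V\in B^{s_p}_{2,\infty}\ \text{ locally in }\Omega,
\qquad
V\in H^s(\Omega)\ \text{ for every }s<s_p .
\end{equation}
The local exponent is optimal for every $p\ne2$, and Poiseuille flow shows that the global one is optimal for $p>2$. It follows that $u\in W^{2,p}(\Omega)$ if $p<(3+\sqrt5)/2$, and that $\pi\in W^{1,p'}(\Omega)$ if $p>(1+\sqrt5)/2$. Both thresholds are sharp for local solutions.

The question comes from numerical analysis. Ot\'arola and Salgado \cite{OS} prove well-posedness and approximation results for several non-Newtonian models. For their model with power growth they bound the error by that of a linear projection, so that any rate depends on the regularity of the solution. Likewise, the rates in \cite{BL,BBDR} are conditional, and those of \cite{BBDR} assume $V\in H^1$ and $\pi\in W^{1,p'}$. We settle the regularity question for the pure power law on smooth domains. We do not treat the edges of a polyhedron, wall damping, or convection. Since $s_p<3/2$, we also do not decide whether $\eps(u)$ is bounded when $n=3$.

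Three difficulties have to be overcome. First, the classical estimate tests the equation with $-\partial_1^2u$, and monotonicity gives the result a sign. The field $(-\partial_1^2)^su$ is also solenoidal, but for $s>1$ monotonicity no longer helps. We prove that the sign nevertheless persists up to $s=s_p$. Second, this nonlocal test has to be localized in the presence of the pressure. Third, at a wall it only controls tangential directions. We recover the normal direction by comparing the solution, at every scale, with shear flows.

Let us recall what was known. The interior estimate $V\in H^1_{\rm loc}$ is classical; see \cite{NW,DK}, and \cite{Cav,GP} for recent variants. It improves to $V\in W^{1,r}_{\rm loc}$ for some unspecified $r>2$ \cite{DK}, which gives the planar theory of \cite{DKS}. At a no-slip wall, the estimates of \cite{BdV,BKR} lose integrability in the normal direction. For the system without pressure, $V\in H^1(\Omega)$ is proved in \cite{BR,BD}. For the scalar $p$-Laplacian, \cite{BS} finds the sharp condition on the data for $V\in H^1_{\rm loc}$. We know of no earlier result that identifies the optimal exponent beyond $s=1$, even for the scalar equation with smooth data.

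Section~\ref{sec:prelim} collects notation, tools, and the flows that show optimality. Section~\ref{sec:line} contains the one dimensional inequality on which everything rests. Interior regularity is proved in section~\ref{sec:int} and boundary regularity in section~\ref{sec:wall}. Section~\ref{sec:fem} derives the finite element rates.

\section{Preliminaries}\label{sec:prelim}

We write $A\lesssim B$ if $A\le CB$ with an inessential constant, and $A\approx B$ if this holds in both directions. For a matrix $P$, let $\bS(P)=|P|^{p-2}P$ and $\bV(P)=|P|^{(p-2)/2}P$. Given a weak solution $(u,\pi)\in W^{1,p}\times L^{p'}$, we abbreviate
\[
E=\eps(u),\qquad S=\bS(E),\qquad V=\bV(E),\qquad \sigma=S-\pi I .
\]
With $\Delta_hw=w(\cdot+h)-w$, our estimates concern the quantity
\[
G_h(V)=|\Delta_h\nabla V|^2+|\nabla V|^2\min\Big\{1,\frac{|h||\nabla V|}{|V|}\Big\}^2 ,
\]
whose last term is understood to vanish where $V=0$.

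\subsection{Shifted $N$-functions}
For $a\ge0$ let $\varphi_a(t)=\int_0^t(a+\tau)^{p-2}\tau\,d\tau$. Its conjugate satisfies $\varphi_a^*(t)\approx(a^{p-1}+t)^{p'-2}t^2$. By \cite{DE}, for all matrices $P,P'$,
\begin{equation}\label{eq:hammer}
\begin{aligned}
(\bS(P)-\bS(P')):(P-P')&\approx|\bV(P)-\bV(P')|^2\\
&\approx\varphi_{|P|}(|P-P'|)\approx\varphi^*_{|P|}(|\bS(P)-\bS(P')|).
\end{aligned}
\end{equation}
By \cite{DKr}, for every $\delta>0$,
\begin{equation}\label{eq:shift}
\varphi_{|P|}(t)\le C_\delta\,\varphi_{|P'|}(t)+\delta|\bV(P)-\bV(P')|^2 .
\end{equation}
Finally, for $0<\theta\le1$,
\begin{equation}\label{eq:scal}
\theta^{\max\{p,2\}}\varphi_a(t)\lesssim\varphi_a(\theta t)\lesssim\theta^q\varphi_a(t).
\end{equation}
Both \eqref{eq:shift} and \eqref{eq:scal} also hold for $\varphi_a^*$, with $p'$ in place of $p$ in \eqref{eq:scal}.

\subsection{The inequalities of Korn and Ne\v cas}
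Let $U$ be a bounded Lipschitz domain, let $\psi$ be $\varphi_a$ or $\varphi_a^*$, and let $\|\cdot\|_\psi$ be the Luxemburg norm on $U$. The following facts hold uniformly in $a$; see \cite{DRS}. Korn's inequality reads
\[
\|\nabla w\|_\psi\lesssim\|\eps(w)\|_\psi+\|w\|_\psi .
\]
After subtracting a rigid motion the last term can be dropped, and the inequality then also holds for the integrals of $\psi$. On a cube, the last term can also be dropped if $w$ vanishes on a face. Ne\v cas' inequality is the dual of the solvability of the divergence equation. It states that if $\nabla\pi=\DIV A+B$, and $\omega$ is a fixed bump function of integral one, then
\[
\Big\|\pi-\int_U\pi\omega\Big\|_\psi\lesssim\|A\|_\psi+\|B\|_\psi .
\]

\subsection{Two explicit flows}\label{sub:ex}
In the channel, with $F=e_1$, the solution is the Poiseuille flow $u=U(x_n)e_1$ with $S_{1n}=\frac12-x_n$. Here $V$ is a constant matrix times $|t|^{p'/2}\operatorname{sgn}t$, with $t=\frac12-x_n$.

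The bending flow $u=(x_1x_2,-\frac12(x_1^2+x_2^2),0,\dots,0)$ has the strain $E=x_2\operatorname{diag}(1,-1,0,\dots,0)$. It solves the equations with $F=0$ and $\pi=S_{22}$. Here $V$ is a constant matrix times $|x_2|^{p/2}\operatorname{sgn}x_2$.

Near zero, $|t|^{q/2}\operatorname{sgn}t$ belongs to $B^{s_p}_{2,\infty}$ but not to $H^{s_p}$. Thus the first flow shows that $s_p$ is optimal for $p>2$, and the second does so for $p<2$.

\section{An inequality on the line}\label{sec:line}

Let $\kappa=2/q-1\in(0,1)$, and let $v:\R\to\R^N$ satisfy $v'\in L^2(\R)$. Define
\[
f=|v|^\kappa v,\qquad g=|v|^{-\kappa}v=|f|^{q-2}f,
\]
\[
D_h=\Delta_hf\cdot\Delta_hg,\qquad Q=|v'|^2-\kappa^2(|v|')^2 .
\]
Then $D_h\approx|\Delta_hv|^2$ and $Q\approx|v'|^2$. Moreover, $Q=f'\cdot g'$ where $v\ne0$. For a bounded kernel $k\ge0$ with $\int_0^\infty h^2k\,dh<\infty$, we study the absolutely convergent integral
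\[
I[k]=\int_0^\infty k(h)\int_\R\big(h^2Q-D_h\big)\,dx\,dh .
\]
Its integrand has no sign.

\begin{lemma}[level crossings]\label{lem:cross}
Let $N=1$ and $K(t)=\int_t^\infty(h-t)k(h)\,dh$. If $\Theta(t)=t^qK(t)$ is bounded and nondecreasing, then
\[
I[k]\gtrsim\int_\R|v'|^2\int_0^\infty\min\Big\{1,\frac{h|v'|}{|v|}\Big\}^2h^{1-q}\,\Theta'(h)\,dh\,dx ,
\]
with a constant that depends only on $q$.
\end{lemma}

\begin{proof}
Let $\gamma(t)=|t|^{q-2}t$, so that $g=\gamma(f)$. For $\alpha<\beta$,
\[
(\beta-\alpha)(\gamma(\beta)-\gamma(\alpha))=\iint_{\alpha<a<b<\beta}\big(\gamma'(a)+\gamma'(b)\big)\,da\,db .
\]
Consequently,
\begin{equation}\label{eq:cake}
\int_0^\infty k(h)\int_\R D_h\,dx\,dh=\iint_{a<b}\big(\gamma'(a)+\gamma'(b)\big)\mu(a,b)\,da\,db ,
\end{equation}
where $\mu(a,b)$ is the integral of $k(y-x)$ over the pairs $x<y$ for which $f(x)$ and $f(y)$ lie on opposite sides of $[a,b]$.

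Call a component $J$ of $\{a<f<b\}$ a \emph{crossing} if $f$ equals $a$ at one of its ends and $b$ at the other. Every pair counted in $\mu(a,b)$ encloses a crossing. The pairs that enclose a given $J$ contribute at most $K(|J|)$. Therefore $\mu(a,b)\le\sum_JK(|J|)$.

Fix a crossing. Let $L=b-a$ and $\Lambda=\int_J|f'|\ge L$. With respect to the probability measure $|f'|\,dx/\Lambda$ on $J$, the mean of $L/|f'|$ is at most $|J|$. Since $K$ is convex and nonincreasing, Jensen's inequality gives
\[
K(|J|)\le\frac1L\int_JK\Big(\frac L{|f'|}\Big)|f'|\,dx .
\]
We sum over the crossings, enlarge their union to $\{a<f<b\}$, and insert the result in \eqref{eq:cake}. For fixed $x$ and $L$, the integral of $\gamma'(a)+\gamma'(a+L)$ over $f-L<a<f$ equals $\gamma(f+L)-\gamma(f-L)$. After the substitution $L=h|f'|$, we find that \eqref{eq:cake} is at most
\[
\int_\R\int_0^\infty|f'|\,\frac{\gamma(f+h|f'|)-\gamma(f-h|f'|)}h\,K(h)\,dh\,dx .
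\]
Note that $f'=0$ almost everywhere on $\{f=0\}$. Elsewhere $Q=\gamma'(f)f'^2$. Since $\int h^2k=2\int K$, we obtain, with $\lambda=|f'|/|f|=\frac2q|v'|/|v|$,
\[
I[k]\ge2\int_\R Q\int_0^\infty m(h\lambda)K(h)\,dh\,dx,
\qquad m(t)=1-\frac{\gamma(1+t)-\gamma(1-t)}{2(q-1)t}.
\]

The function $m$ changes sign, but it has a useful primitive. Let
\[
M(t)=1-\frac{(1+t)^q-|1-t|^q}{2qt}=1-\fint_{1-t}^{1+t}\gamma .
\]
With $T=1/t$ we have $t^{1-q}M(t)=T^{q-1}-\frac1{2q}\big((T+1)^q-|T-1|^q\big)$. Differentiation gives
\[
\big(t^{1-q}M(t)\big)'=-(q-1)\,t^{-q}m(t).
\]
An integration by parts, in which the boundary terms vanish, then yields
\[
\int_0^\infty m(h\lambda)K(h)\,dh=\frac1{q-1}\int_0^\infty M(h\lambda)\,h^{1-q}\,\Theta'(h)\,dh .
\]

It remains to see that $M(t)\approx\min\{1,t\}^2$. For $0<t\le1$, strict concavity of $\gamma$ on $[0,\infty)$ gives $M(t)>0$. For $t>1$, oddness and concavity give
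\[
1-M(t)=\frac1{2t}\int_{t-1}^{t+1}\gamma\le t^{q-2}<1 .
\]
Finally, $M(t)\sim\frac16(q-1)(2-q)t^2$ as $t\to0$, and $M(t)\to1$ as $t\to\infty$.
\end{proof}

\begin{theorem}[coercivity]\label{thm:line}
Let $k_\epsilon(h)=(\epsilon+h)^{-q-2}$. For every $\epsilon>0$,
\[
\epsilon^{1-q}\int_\R G_\epsilon(v)\,dx\lesssim I[k_\epsilon],
\]
with a constant that depends only on $q$ and $N$.
\end{theorem}

\begin{proof}
By scaling we may take $\epsilon=1$. Set $Z=\int|v'|^2\min\{1,|v'|/|v|\}^2\,dx$.

\emph{The scalar case.} Let $N=1$. Write $k_1=k+c_0\mathbf 1_{(0,1)}$ with $0<c_0\le\frac1{48}$. Then $k\ge0$, and the function associated with $k$ in Lemma~\ref{lem:cross} is
\[
\Theta(t)=\frac1{q(q+1)}\Big(\frac t{1+t}\Big)^q-\frac{c_0}2\,t^q(1-t)_+^2 .
\]
It is bounded and nondecreasing, and $\Theta'(t)\ge t^{q-1}/48$ on $(0,1)$. Hence $I[k]\ge cZ$, with $c$ independent of $c_0$.

To estimate $I[\mathbf 1_{(0,1)}]$, let $a=v(x)$, $b=v(x+h)$ and $d=|b-a|$. We claim that
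\begin{equation}\label{eq:quartic}
D_h(x)-(1-\kappa^2)d^2\lesssim\frac{d^4}{(|a|+|b|)^2}
\lesssim h\int_x^{x+h}|v'|^2\min\Big\{1,\frac{h|v'|}{|v|}\Big\}^2 .
\end{equation}
If $b/a=e^\ell\in[\frac12,2]$, the left hand side equals
\[
2ab\big[\kappa^2(\cosh\ell-1)-(\cosh\kappa\ell-1)\big]=O(a^2\ell^4).
\]
Otherwise $d\approx|a|+|b|$. This proves the first inequality. For the second, consider the points of $(x,x+h)$ at which $v$ lies between $a$ and $b$ and $|v'|\ge d/(2h)$. The integral of $|v'|$ over this set is at least $d/2$. On it, the minimum in \eqref{eq:quartic} is at least $d/(2|a|+2|b|)$. The claim follows.

Since $Q=(1-\kappa^2)v'^2$, we deduce from \eqref{eq:quartic} that
\[
I[\mathbf 1_{(0,1)}]\ge(1-\kappa^2)\int_0^1\Big(h^2\|v'\|_{L^2}^2-\|\Delta_hv\|_{L^2}^2\Big)dh-CZ .
\]
By Plancherel's theorem the integral is comparable to $\int\min\{1,\xi^2\}|\widehat{v'}|^2d\xi$, which controls $\|\Delta_1v'\|_{L^2}^2$. Choosing $c_0$ small finishes the scalar case.

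\emph{The vector valued case.} For every $\beta>0$, rotation invariance gives
\begin{equation}\label{eq:MZ}
|z|^{\beta-1}z=c_\beta\int_{S^{N-1}}|z\cdot e|^{\beta-1}(z\cdot e)\,e\,de,\qquad z\in\R^N .
\end{equation}
Let $v^e$, $D_h^e$ and $Q^e$ be the quantities built from the scalar function $f\cdot e$. With $\beta=q-1$, identity \eqref{eq:MZ} shows that $D_h=c\int D_h^e\,de$. Since $q-2>-1$, we may differentiate \eqref{eq:MZ} at $z\ne0$, and this gives $Q=c\int Q^e\,de$. In particular $(v^e)'\in L^2$ for almost every $e$, and $I[k_1]$ is a constant times the average of the scalar forms.

With $\beta=q/2$, identity \eqref{eq:MZ} gives $v=c\int v^ee\,de$. Hence $\|\Delta_1v'\|_{L^2}^2\lesssim\int\|\Delta_1(v^e)'\|_{L^2}^2\,de$. Finally,
\[
Z\approx\int|f|^{q-2}|f'|^2\min\{1,|f'|/|f|\}^2\,dx .
\]
We have $|f\cdot e|\le|f|$ for all $e$, and $|f'\cdot e|\gtrsim|f'|$ on a fixed proportion of the sphere. Thus $Z$ is also controlled by the average of its scalar counterparts.
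\end{proof}

Fix a probability density $\varrho\in C_0^\infty(2,3)$, and define the cutoff $\chi_1(x)=\int_{|x|}^\infty\varrho$.

\begin{corollary}[localization]\label{cor:loc}
If $v\in H^1(-5,5)$ and $0<\epsilon\le1$, then
\[
\epsilon^{1-q}\int_{-1}^1G_\epsilon(v)\,dx\le C\int_0^1k_\epsilon(h)\int\chi_1\big(h^2Q-D_h\big)\,dx\,dh+C\|v'\|^2_{L^2(-5,5)} .
\]
\end{corollary}

\begin{proof}
For $t\in(2,3)$, apply Theorem~\ref{thm:line} to the continuous function that equals $v$ on $[-t,t]$ and is constant on each side. The range $h>1$ contributes at most $C\|v'\|^2$, because $q>1$.

For $h<1$, the integral of $D_h$ for the modified function differs from $\int_{-t}^tD_h\,dx$ only through points within $h$ of $\pm t$. The difference is at most
\[
Ch^2\int_{||x|-t|<2h}|v'|^2\,dx .
\]
Its average with respect to $\varrho(t)\,dt$ is at most $Ch^3\|v'\|^2$. Since $q<2$, the integral $\int_0^1h^3k_\epsilon\,dh$ is bounded uniformly in $\epsilon$.
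\end{proof}

\begin{remark}[earlier inequalities]
For $f\in C_0^\infty$, the form $I[k_\epsilon]$ tends, as $\epsilon\to0$, to a positive multiple of $\int|f|^{q-2}f\cdot(-\partial^2)^{s_p}f\,dx$. This integral is therefore nonnegative. For exponents $s\le1$ the corresponding statement is the Stroock--Varopoulos inequality \cite{Var}. It fails for differential operators of order larger than two \cite{LM}, and \cite{LS} contains counterexamples and some positive results for $s>1$.

The reduction \eqref{eq:MZ} is the device of Marcinkiewicz and Zygmund \cite{MZ}. Decompositions of difference integrals by levels are familiar from rearrangement inequalities such as \cite{GR}. The second term of $G_h$ is a relative of the quantities in the inequalities of Bernis \cite{Ber}.
\end{remark}

\section{Regularity in the interior}\label{sec:int}

\subsection{An estimate in one direction}
We treat two situations at once.
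\begin{enumerate}
\item[(i)] The pair $(u,\pi)$ solves the differential equations in $\cQ=(-1,1)^n$, the map $\Phi$ is the identity, and $e$ is any coordinate vector. For some traceless symmetric $E_0$,
\[
\int_\cQ|V-\bV(E_0)|^2+\varphi^*_{|E_0|}\big(\|F\|_{W^{1,\infty}(\cQ)}\big)\le1 .
\]
\item[(ii)] The pair $(u,\pi)$ solves \eqref{eq:pStokes}, and $E_0=0$. The map $\Phi$ is a smooth chart from the closure of $\cQ=(-1,1)^{n-1}\times(0,1)$ into $\bar\Omega$ that sends $\{z_n=0\}$ into $\partial\Omega$. The vector $e$ is one of $e_1,\dots,e_{n-1}$.
\end{enumerate}
All fields keep their Cartesian components and are regarded as functions of $z\in\cQ$. In this subsection $\Delta_h$ stands for $\Delta_{he}$, and $G_h^e$ denotes $G_h$ with $\nabla$ replaced by $\partial_e$. The constants depend only on $n$ and $p$ in case (i). In case (ii) they also depend on the data and the chart.

\begin{proposition}[directional estimate]\label{prop:dir}
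For all sufficiently small $h>0$,
\[
\int_{\frac34\cQ}\Big(|\partial_eV|^2+h^{1-q}G^e_h(V)\Big)dz\lesssim1 .
\]
\end{proposition}

\begin{proof}
Each step is carried out on a slightly smaller cube than the previous one. This happens only finitely many times.

\emph{Step 1: normalization.} Let $\psi=\varphi_{|E_0|}$. In case (i), subtract from $u$ an affine map with strain $E_0$, and from $\sigma$ a matrix of the form $\bS(E_0)-cI$. This changes neither the equation $\DIV\sigma=-F$ nor the differences of $\sigma$ and $\nabla u$. By \eqref{eq:hammer} and the inequalities of Korn and Ne\v cas, we can arrange in both cases that
\[
\|u\|_\psi+\|\nabla u\|_\psi+\|\sigma\|_{\psi^*}+\|F\|_{\psi^*}+\|\nabla F\|_{\psi^*}\lesssim1 .
\]
With $J=\det\nabla\Phi>0$ and $\tau=\sigma\operatorname{cof}\nabla\Phi$, the Piola identities read
\begin{equation}\label{eq:piola}
\DIV_z\tau=-JF,\qquad\tau:\nabla_zu=J\,\sigma:\nabla_xu .
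\end{equation}

\emph{Step 2: differences of $\nabla u$ and $\tau$.} Suppose that, for some $s\in[0,1]$,
\begin{equation}\label{eq:Hs}
\|\Delta_hV\|_{L^2}\lesssim|h|^s .
\end{equation}
This is true for $s=0$. By \eqref{eq:hammer}--\eqref{eq:scal}, for $0<\theta\le1$,
\[
\psi(|\Delta_hE|/\theta)\lesssim\theta^{-\max\{p,2\}}|\Delta_hV|^2+|V-\bV(E_0)|^2 ,
\]
and similarly for $S$. Hence $\|\Delta_hE\|_\psi\lesssim|h|^{\lambda_1}$ and $\|\Delta_hS\|_{\psi^*}\lesssim|h|^{\lambda_2}$, where
\[
\lambda_1=\frac{2s}{\max\{p,2\}},\qquad\lambda_2=\frac{2s}{\max\{p',2\}},\qquad
\lambda:=\lambda_1+\lambda_2=s\Big(3-\frac2q\Big).
\]

The strain of $\Delta_hu$ differs from $\Delta_hE$ by $O(|h||\nabla u(\cdot+he)|)$, and $\|\Delta_hu\|_\psi\lesssim|h|$. By \eqref{eq:piola}, the gradient of $\Delta_h\pi$ is the divergence of $\Delta_hS+O(|h||\sigma(\cdot+he)|)$ plus a term of norm $O(|h|)$. The mean of $\Delta_h\pi$ against a bump function also has norm $O(|h|)$. The inequalities of Korn and Ne\v cas therefore give
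\begin{equation}\label{eq:diffs}
\|\Delta_h\nabla_zu\|_\psi\lesssim|h|^{\lambda_1},\qquad\|\Delta_h\tau\|_{\psi^*}\lesssim|h|^{\lambda_2}.
\end{equation}

\emph{Step 3: expansion of the energy of differences.} Let $\chi\ge0$ be a smooth cutoff, which in case (ii) need not vanish on $\{z_n=0\}$. Set
\[
P(h)=\int\chi\,\Delta_hS:\Delta_hE\,dz=\int\chi\,\Delta_h\sigma:\Delta_h\nabla_xu\,dz\ge0 .
\]
Freezing the coefficients in \eqref{eq:piola} at $z$, we write $P(h)=R_0(h)+hR_1(h)$, where
\[
R_0(h)=\int\frac\chi J\,\Delta_h\tau:\nabla_z\Delta_hu\,dz .
\]
The term $R_1$ vanishes in case (i). In case (ii) it is a finite sum of integrals
\begin{equation}\label{eq:corr}
\int c(z,h)\,a(z+ihe)\,b(z+jhe)\,dz,\qquad i,j\in\{0,1\},
\end{equation}
where $c$ is smooth, $a$ is a component of $\tau$, and $b$ is a component of $\nabla_zu$. Since $\chi\Delta_hu/J$ is an admissible test function,
\[
R_0(h)=\int\Big(\frac\chi J\,\Delta_h(JF)-\Delta_h\tau\,\nabla_z\frac\chi J\Big)\cdot\Delta_hu\,dz .
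\]
Thus $R_0$ is a sum of integrals \eqref{eq:corr} in which $a$ is a component of $\tau$ or $JF$, and $b$ is a component of $u$. Its derivative is then a sum of such integrals with $b$ a component of $u$ or $\partial_eu$.

Let $\lambda\notin\{0,1\}$. We claim that every integral \eqref{eq:corr} is of class $C^\lambda$ in $h$, which for $\lambda>1$ means $C^{1,\lambda-1}$. For $i=j$ it is smooth, as a change of variables shows. For $i\neq j$, first let $c$ be independent of $h$ and absorb it into $a$. A second difference of step $t$ in the variable $h$ is then, up to sign, the integral of $\Delta_ta$ times a translate of $\Delta_tb$. By \eqref{eq:diffs} it is $O(|t|^\lambda)$, and this characterizes $C^\lambda$. The same bound holds for all derivatives of $c$ with respect to its second argument, which proves the claim.

Hence $R_0'$ and $R_1$ are bounded in $C^\lambda$, or in $L^\infty$ if $\lambda=0$. Since $P\ge0$ and $P(0)=0$, Taylor's formula yields
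\begin{equation}\label{eq:exp}
\begin{aligned}
P(h)&=O(|h|^{1+\lambda})&&\text{if }0\le\lambda<1,\\
P(h)&=c_\chi h^2+O(|h|^{1+\lambda}),\quad c_\chi\lesssim1,&&\text{if }1<\lambda<2 .
\end{aligned}
\end{equation}

\emph{Step 4: conclusion.} By \eqref{eq:hammer} and \eqref{eq:exp}, we may replace $s$ in \eqref{eq:Hs} by $\min\{1,(1+\lambda)/2\}$. If $\lambda=1$, we first decrease $s$ slightly. The map $s\mapsto\frac12+s(\frac32-\frac1q)$ has slope in $(\frac12,1)$, so its fixed point exceeds one. After finitely many steps we reach $s=1$, that is, $\|\partial_eV\|_{L^2}\lesssim1$. Then \eqref{eq:exp} holds with
\[
\lambda=3-\frac2q\in(q,2).
\]

On almost every line parallel to $e$ we are now in the setting of section~\ref{sec:line}, with $v=V$. The pair $(f,g)$ is $(S,E)$ if $p>2$ and $(E,S)$ if $p<2$, so that $D_h=\Delta_hS:\Delta_hE$. Fatou's lemma gives $\int\chi Q\le c_\chi$. Therefore
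\[
\int\chi\,\big(h^2Q-D_h\big)\,dz\le Ch^{1+\lambda}.
\]
Take for $\chi$ a dilate of $\chi_1$ in the direction $e$, multiplied by a cutoff in the other variables. Apply Corollary~\ref{cor:loc} on each line and integrate. Since $\lambda>q$, the integral $\int_0^1k_\epsilon(h)h^{1+\lambda}\,dh$ is bounded uniformly in $\epsilon$. A covering argument completes the proof.
\end{proof}

\subsection{The interior estimate}

\begin{theorem}[interior regularity]\label{thm:int}
Let $\cQ$ be a cube of side $r$, and let $(u,\pi)$ solve the differential equations of \eqref{eq:pStokes} in $2\cQ$. For $0<|h|\le r/4$ and every traceless symmetric $E_0$,
\begin{multline*}
r^2\fint_\cQ\Big(|\nabla V|^2+\Big(\frac r{|h|}\Big)^{q-1}G_h(V)\Big)\\
\lesssim\fint_{2\cQ}|V-\bV(E_0)|^2+\varphi^*_{|E_0|}\big(r\|F\|_{L^\infty}+r^2\|\nabla F\|_{L^\infty}\big),
\end{multline*}
where the constant depends only on $n$ and $p$. In particular, $V\in B^{s_p}_{2,\infty}$ locally.
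\end{theorem}

\begin{proof}
By scaling and homogeneity we are in case (i). Proposition~\ref{prop:dir}, applied in the $n$ coordinate directions, bounds $\nabla V$ and the second term of $G_h$. Let $W$ be the product of $V-\bV(E_0)$ with a cutoff. Then $\|\Delta_{he_i}\partial_iW\|^2_{L^2}\lesssim h^{q-1}$ for all $i$ and all $h>0$. Averaging over $h\in(0,1/R)$ gives
\[
\int_{|\xi|>R}|\xi|^2|\widehat W|^2\,d\xi\lesssim R^{1-q}.
\]
This implies $\|\Delta_h\nabla W\|^2_{L^2}\lesssim|h|^{q-1}$ for every vector $h$.
\end{proof}

\begin{remark}[other systems]
With the pressure and the constraint removed, the same proof gives Theorem~\ref{thm:int} for the symmetric $p$-Laplace system and for the $p$-Laplace equation and system. For $p>2$, the function $|x_1|^{p'}$ shows that the exponent is optimal already for the scalar equation with a constant right hand side.
\end{remark}

\section{Regularity up to the wall}\label{sec:wall}

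Near the boundary we write $x=\xi+y\nu(\xi)$, where $\xi\in\partial\Omega$, $\nu$ is the inner normal, and $0<y<y_0$. Let $\|\cdot\|_r$ denote the norm of $L^2(\partial\Omega\times(0,r))$, and define
\[
V_r(\xi)=\fint_0^rV(\xi+y\nu)\,dy,\qquad N(r)=\|V-V_r\|_r,\qquad T(r)=r\|\nabla_\xi V\|_r .
\]
Case (ii) of Proposition~\ref{prop:dir}, applied in finitely many charts $(z',y)$, shows that $T$ is finite if $y_0$ is small. It also shows that, in each chart and for each tangential index $\alpha$,
\begin{equation}\label{eq:tan}
\big\|\partial_\alpha V-\rho^{-1}\Delta_{\rho e_\alpha}V\big\|_{L^2}\lesssim\rho^{(q-1)/2}.
\end{equation}

\subsection{Comparison with shear flows}

\begin{lemma}[decay]\label{lem:decay}
For all $\theta,\delta\in(0,1)$ and all small $r$,
\[
N(\theta r)^2\le(C\theta^{1+q}+\delta)N(r)^2+C_\delta\Big(T(r)^2+r^q\big(r+\|V\|_r^2\big)\Big).
\]
\end{lemma}

\begin{proof}
Fix a boundary point and rotate so that $\nu=e_n$ there. Parametrize $\partial\Omega$ over its tangent plane, and rescale $x$ and $u$ by the factor $r$. We obtain a chart $z=(z',y)$ on a unit box $\cQ'\times(0,1)$ in which, with $\tau$ as in \eqref{eq:piola},
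\[
\DIV_z\tau=O(r),\qquad|\tau-\sigma|\lesssim r|\sigma|,\qquad|\eps_z(u)-E|\lesssim r|\nabla u| .
\]
Normalize $\pi$ on the box and let $Y=1+\int|V|^2$. Since $u=0$ for $y=0$, the inequalities of Korn and Ne\v cas give $\int(|\nabla u|^p+|\sigma|^{p'})\lesssim Y$.

Let $\bar V(y)$ be the mean of $V(\cdot,y)$ over $\cQ'$. Set $\bar E=\bV^{-1}(\bar V)$, $\bar S=\bS(\bar E)$ and $\psi_y=\varphi_{|\bar E(y)|}$. Define
\[
X^2=\int_0^1\!\!\int_0^1|\bar V(y)-\bar V(y')|^2\,dy\,dy',\qquad
H^2=\int|V-\bar V|^2\,dz+r^qY,
\]
\[
\mathsf s(y)=r+\int_{\cQ'}\big(|S-\bar S|+r|\sigma|\big)\,dz',\qquad
\mathsf e(y)=\int_{\cQ'}\big(|E-\bar E|+r|\nabla u|\big)\,dz' .
\]
Jensen's inequality and \eqref{eq:hammer}--\eqref{eq:scal} imply
\begin{equation}\label{eq:se}
\int_0^1\big(\psi_y^*(\mathsf s(y))+\psi_y(\mathsf e(y))\big)\,dy\lesssim H^2 .
\end{equation}

\emph{Step 1: the shear stress is almost affine.} Let $\omega\in C_0^\infty(\cQ')$ have integral one, and let $\alpha,\beta<n$. In this step and the next, integrals are taken over $\cQ'$. Against a derivative of $\omega$, we may replace $S$ by $S-\bar S$. Testing the tangential equations with $\omega$, and the normal equation with $\partial_\alpha\omega$, we find
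\[
\frac d{dy}\int\tau_{\alpha n}\omega=\int\tau_{nn}\partial_\alpha\omega+O(\mathsf s),\qquad
\frac d{dy}\int\tau_{nn}\partial_\alpha\omega=O(\mathsf s).
\]
In the first identity we used that $\int\tau_{nn}\partial_\alpha\omega=-\int\pi\partial_\alpha\omega+O(\mathsf s)$. Hence there is a symmetric matrix function $S^*(y)=A+yB$, whose only nonzero entries are those with indices $\alpha n$ and $n\alpha$, such that
\[
|\bar S_{\alpha n}(y)-S^*_{\alpha n}(y)|\lesssim\mathsf s(y)+\|\mathsf s\|_{L^1}.
\]

\emph{Step 2: the other strains are small.} In the same way,
\[
\frac d{dy}\int u_\alpha\partial_\beta\omega=\int u_n\partial_{\alpha\beta}\omega+O(\mathsf e),\qquad
\frac d{dy}\int u_n\partial_{\alpha\beta}\omega=O(\mathsf e).
\]
Both integrals vanish at $y=0$. Moreover,
\[
\bar E_{\alpha\beta}=-\frac12\int\big(u_\alpha\partial_\beta\omega+u_\beta\partial_\alpha\omega\big)+O(\mathsf e),
\]
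and $\bar E$ is traceless. Therefore
\[
|\bar E_{\alpha\beta}(y)|+|\bar E_{nn}(y)|\lesssim\mathsf e(y)+\|\mathsf e\|_{L^1}.
\]

\emph{Step 3: comparison.} Let $E^*=\bS^{-1}(S^*)$ and $V^*=\bV(E^*)$. The matrix $E^*$ also has only shear entries. By Steps 1 and 2,
\[
(\bar S-S^*):(\bar E-E^*)\lesssim\big(\mathsf s+\|\mathsf s\|_{L^1}\big)|\bar E-E^*|+|\bar S-S^*|\big(\mathsf e+\|\mathsf e\|_{L^1}\big).
\]
Young's inequality for $\psi_y$, together with \eqref{eq:hammer}, gives
\[
|\bar V-V^*|^2\lesssim\psi_y^*\big(\mathsf s+\|\mathsf s\|_{L^1}\big)+\psi_y\big(\mathsf e+\|\mathsf e\|_{L^1}\big).
\]
By Jensen's inequality and \eqref{eq:shift},
\[
\psi_y^*(\|\mathsf s\|_{L^1})\le\int_0^1\Big(C_\delta\psi^*_{y'}(\mathsf s(y'))+\delta|\bar V(y)-\bar V(y')|^2\Big)dy' ,
\]
and the same holds for $\mathsf e$. In view of \eqref{eq:se},
\begin{equation}\label{eq:close}
\int_0^1|\bar V-V^*|^2\,dy\le\delta X^2+C_\delta H^2 .
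\end{equation}

\emph{Step 4: decay of the profile.} Let $b^2=(|A|+|B|)^{p'-2}|B|^2$. By \eqref{eq:hammer} and \eqref{eq:scal}, we have $|V^*(y)-V^*(0)|^2\lesssim y^qb^2$. Also $|V^*(y)-V^*(y')|\approx b$ whenever $|y-y'|\ge\frac12$. Together with \eqref{eq:close}, the latter gives $b^2\lesssim X^2+C_\delta H^2$. Consequently,
\[
\int_{\{y<\theta\}}|V-V^*(0)|^2\,dz\le(C\theta^{1+q}+C\delta)X^2+C_\delta H^2 .
\]

We scale back and sum over a covering of $\partial\Omega$ with bounded overlap. The terms $X^2$ add up to at most $CN(r)^2$. By Poincar\'e's inequality, the terms $H^2$ add up to at most $C\big(T(r)^2+r^q(r+\|V\|_r^2)\big)$.
\end{proof}

\subsection{The global estimate}

\begin{theorem}[global regularity]\label{thm:glob}
Let $(u,\pi)$ solve \eqref{eq:pStokes}, and let $1<s<s_p$. Then $V\in H^1(\Omega)$ and
\begin{equation}\label{eq:glob}
\int_{\Omega\cap(\Omega-h)}G_h(V)+\int_\Omega|\nabla V|^2\min\Big\{1,\frac{|h||\nabla V|}{|V|}\Big\}^2\lesssim|h|^{2s-2}.
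\end{equation}
The constant depends only on $\Omega$, $p$, $s$ and $\|F\|_{W^{1,\infty}(\Omega)}$. In particular, $V\in H^s(\Omega)$ for every $s<s_p$.
\end{theorem}

\begin{proof}
We first show that
\begin{equation}\label{eq:NT}
N(r)+T(r)\lesssim r^s,\qquad\|V\|_r\lesssim r^{1/2}.
\end{equation}
Fix $r_*>0$, and let $\mathcal A<\infty$ be the supremum of $r^{-s}(N(r)+T(r))$ over $r_*\le r\le y_0$. For $\rho\ge r_*$,
\[
\|V_\rho-V_{2\rho}\|_{L^2(\partial\Omega)}\le\rho^{-1/2}N(2\rho)\lesssim\mathcal A\rho^{s-1/2}.
\]
Let $r\ge r_*$ and $\rho=Mr$, where $M$ is a power of two and $\rho$ is small. Summing over dyadic scales, we obtain
\[
\|V-V_\rho\|_r\lesssim\mathcal A\,r^{1/2}\rho^{s-1/2},\qquad\|V\|_r\lesssim(1+\mathcal A)\,r^{1/2}.
\]
We also have $\|\nabla_\xi V_\rho\|_r\le(r/\rho)^{1/2}T(\rho)/\rho$. In \eqref{eq:tan} we split $V=(V-V_\rho)+V_\rho$ inside the difference quotient. This gives
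\begin{equation}\label{eq:T}
T(r)\le CM^{s-3/2}\mathcal A\,r^s+C_M\,r^{s_p}.
\end{equation}

Now apply Lemma~\ref{lem:decay} at the scale $r/\theta$, and use \eqref{eq:T} at that scale. For $r_*\le r\le r_0$, with $r_0$ small,
\[
\frac{N(r)^2}{r^{2s}}\le\Big(C\theta^{1+q-2s}+\delta\theta^{-2s}+C_{\delta,\theta}\big(M^{2s-3}+r_0^{1+q-2s}\big)\Big)\mathcal A^2+C_{\delta,\theta,M}.
\]
Recall that $2s<1+q<3$. Choosing $\theta$, $\delta$, $M$ and $r_0$, in this order, we obtain $N(r)+T(r)\le(\frac12\mathcal A+C)r^s$. For $r\ge r_0$ this bound is trivial. Hence $\mathcal A\le2C$, independently of $r_*$, and \eqref{eq:NT} follows.

Next, cover the layer $L_r=\{r<y<2r\}$ by cubes of side comparable to $r$ whose doubles lie in $\{0<y<4r\}$ and have bounded overlap. Apply Theorem~\ref{thm:int} on each cube, taking for $\bV(E_0)$ the mean of $V$ over a boundary box of size comparable to $r$ that contains the double. By \eqref{eq:shift} and \eqref{eq:scal}, the forcing term is at most $Cr^q(1+|\bV(E_0)|^2)$. Thus \eqref{eq:NT} yields, for $|h|\le cr$,
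\[
\int_{L_r}|\nabla V|^2\lesssim r^{2s-2},\qquad
\int_{L_r}G_h(V)\lesssim|h|^{q-1}r^{2s-1-q}.
\]
We sum the second bound over the dyadic layers with $r\ge|h|/c$. On the remaining set $\{y\lesssim|h|\}$ we use the first bound. Both sums are $O(|h|^{2s-2})$. Away from the boundary, Theorem~\ref{thm:int} applies directly.
\end{proof}

\begin{corollary}[second derivatives and pressure]\label{cor:golden}
The solution of \eqref{eq:pStokes} has the following properties.
\begin{enumerate}
\item[(a)] If $p<(3+\sqrt5)/2$, then $u\in W^{2,p}(\Omega)$.
\item[(b)] If $p>(1+\sqrt5)/2$, then $S$ and $\pi$ belong to $W^{1,p'}(\Omega)$.
\item[(c)] If $n\ge3$, then $\nabla u\in L^t(\Omega)$ for all $t<np/(n-1-q)$. If $n=2$, then $V\in C^{0,\beta}(\bar\Omega)$ for all $\beta<(q-1)/2$.
\end{enumerate}
For local solutions, (a) and (b) fail outside the stated ranges.
\end{corollary}

\begin{proof}
Let $2<\beta<2s<1+q$. Multiply \eqref{eq:glob} by $|h|^{1-\beta}$ and integrate over $|h|\in(0,1)$. This gives
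\[
\int_\Omega|V|^{2-\beta}|\nabla V|^\beta<\infty .
\]
For $1<\beta\le2$ the same conclusion follows from $V\in H^1(\Omega)$. By the chain rule, applied to a regularization of the powers,
\[
|\nabla E|^p\lesssim|V|^{2-p}|\nabla V|^p,\qquad|\nabla S|^{p'}\lesssim|V|^{2-p'}|\nabla V|^{p'}.
\]
The conditions $p<1+q$ and $p'<1+q$ are exactly those of (a) and (b). Since $\nabla^2u$ is a linear function of $\nabla E$, and $\nabla\pi=F+\DIV S$, both statements follow. Statement (c) is the Sobolev embedding combined with Korn's inequality.

For the Poiseuille flow, $|\nabla E|\approx|t|^{p'-2}$, which is not in $L^p$ if $p\ge(3+\sqrt5)/2$. For the bending flow, $|\nabla\pi|\approx|x_2|^{p-2}$, which is not in $L^{p'}$ if $p\le(1+\sqrt5)/2$.
\end{proof}

Thus, on our domains and for $p>(1+\sqrt5)/2$, the regularity assumed in \cite{BBDR} always holds.

\section{Discretization}\label{sec:fem}

Let $\Omega$ be the channel, and let $\mathcal T_h$ be a quasiuniform simplicial mesh of size $h$. Let $Z_h\subset W^{1,p}_0(\Omega)$ be a space of solenoidal piecewise polynomials of fixed degree. The discrete velocity $u_h\in Z_h$ is defined by
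\[
\int_\Omega\bS(\eps(u_h)):\eps(v_h)=\int_\Omega F\cdot v_h\qquad\forall v_h\in Z_h .
\]
We assume that there is a linear interpolant $\Pi_h$ that maps the solenoidal fields of $W^{1,p}_0(\Omega)$ into $Z_h$ and is local in the following sense. Each $T\in\mathcal T_h$ lies in a box $\omega_T\subset\bar\Omega$, with sides comparable to $h$, such that $\Pi_hv|_T$ depends only on $v|_{\omega_T}$. It reproduces quadratic polynomials and satisfies
\[
\|\nabla\Pi_hv\|_{L^\infty(T)}\lesssim\fint_{\omega_T}\big(|\nabla v|+h^{-1}|v|\big).
\]
This is the usual local Fortin property. The model is the Scott--Vogelius pair of degree at least $n$ on barycentric refinements \cite{GN}.

\begin{theorem}[error estimate]\label{thm:fem}
For every $s<s_p$,
\[
\|\bV(\eps(u))-\bV(\eps(u_h))\|_{L^2(\Omega)}\lesssim h^s .
\]
If $p>2$ and $F=e_1$, then the error is at least $ch^{s_p}$, whatever the polynomial degree.
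\end{theorem}

\begin{proof}
Galerkin orthogonality, \eqref{eq:hammer} and Young's inequality bound the error by a multiple of $\|V-\bV(\eps(\Pi_hu))\|_{L^2}$. Fix $T$, and let $x_T$ be the center of $\omega_T$. Let $L$ be the affine matrix function that has the same mean, and the same mean gradient, as $V$ on $\omega_T$. Set
\[
e_0=|L(x_T)|,\qquad e_1=h|\nabla L|,\qquad e_2^2=h^2\fint_{\omega_T}|\nabla V-\nabla L|^2 .
\]
If $e_1<ce_0$, with $c$ small, let $P$ be the first order Taylor polynomial of $\bV^{-1}(L)$ at $x_T$. Otherwise let $P=\bV^{-1}(L(x_T))$. In both cases $|P|\approx a:=|P(x_T)|$ on $\omega_T$, and
\[
\fint_{\omega_T}|V-\bV(P)|^2\lesssim\eta_T^2:=e_2^2+e_1^2\min\{1,e_1/e_0\}^2 .
\]

An affine symmetric matrix function is the strain of a quadratic field $w$. We choose the rigid part of $w$ so that the inequalities of Korn and Poincar\'e apply to $u-w$. Then
\begin{align*}
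\fint_T|\bV(P)-\bV(\eps(\Pi_hu))|^2&\lesssim\fint_T\varphi_a\big(|\nabla\Pi_h(u-w)|\big)\\
&\lesssim\fint_{\omega_T}\varphi_a(|E-P|)\lesssim\eta_T^2 .
\end{align*}

It remains to sum the $\eta_T^2$. Either $e_1\lesssim e_2$, or Chebyshev's inequality shows that $h|\nabla V|\ge e_1/2$ and $|V|\lesssim e_0+e_1$ on half of $\omega_T$. In both cases,
\[
\eta_T^2\lesssim e_2^2+h^2\fint_{\omega_T}|\nabla V|^2\min\{1,h|\nabla V|/|V|\}^2 .
\]
Moreover, $\sum_T|T|e_2^2\lesssim h^2\sup_{|k|\lesssim h}\|\Delta_k\nabla V\|_{L^2}^2$. Hence \eqref{eq:glob} gives $\sum_T|T|\eta_T^2\lesssim h^{2s}$.

For the lower bound, consider the Poiseuille flow of section~\ref{sub:ex}. Its strain is a multiple of $|t|^{p'-1}\operatorname{sgn}t$ with $0<p'-1<1$, so it is not a polynomial on any open set. By scaling and compactness, every element that meets the plane $\{x_n=\frac12\}$ contributes at least $ch^{n+p'}$ to the squared error. There are at least $ch^{1-n}$ such elements, and $1+p'=2s_p$.
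\end{proof}

For $p=3$, for instance, the best order of convergence is $5/4$, and such elements achieve it up to an arbitrarily small loss.

\begin{thebibliography}{99}
\bibitem{BL} J.~W. Barrett and W.~B. Liu, \emph{Quasi-norm error bounds for the finite element approximation of a non-Newtonian flow}, Numer. Math. 68 (1994).
\bibitem{BD} L.~Behn and L.~Diening, \emph{Global regularity for nonlinear systems with symmetric gradients}, arXiv:2310.17310.
\bibitem{BdV} H.~Beir\~ao da Veiga, \emph{On the Ladyzhenskaya--Smagorinsky turbulence model of the Navier--Stokes equations in smooth domains. The regularity problem}, J. Eur. Math. Soc. 11 (2009), 127--167.
\bibitem{BKR} H.~Beir\~ao da Veiga, P.~Kaplick\'y and M.~R\r u\v zi\v cka, \emph{Boundary regularity of shear thickening flows}, J. Math. Fluid Mech. 13 (2011).
\bibitem{BBDR} L.~Belenki, L.~C. Berselli, L.~Diening and M.~R\r u\v zi\v cka, \emph{On the finite element approximation of $p$-Stokes systems}, SIAM J. Numer. Anal. 50 (2012).
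\bibitem{Ber} F.~Bernis, \emph{Integral inequalities with applications to nonlinear degenerate parabolic equations}, in Nonlinear Problems in Applied Mathematics, SIAM, 1996.
\bibitem{BR} L.~C. Berselli and M.~R\r u\v zi\v cka, \emph{Global regularity for systems with $p$-structure depending on the symmetric gradient}, arXiv:1712.02649.
\bibitem{BS} L.~Brasco and F.~Santambrogio, \emph{A sharp estimate \`a la Calder\'on--Zygmund for the $p$-Laplacian}, Commun. Contemp. Math. 20 (2018).
\bibitem{Cav} A.~Cavagnoli, \emph{Higher differentiability for solutions to stationary $p$-Stokes systems under sub-quadratic growth conditions}, arXiv:2507.03499.
\bibitem{DE} L.~Diening and F.~Ettwein, \emph{Fractional estimates for non-differentiable elliptic systems with general growth}, Forum Math. 20 (2008).
\bibitem{DK} L.~Diening and P.~Kaplick\'y, \emph{$L^q$ theory for a generalized Stokes system}, Manuscripta Math. 141 (2013), 333--361.
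\bibitem{DKS} L.~Diening, P.~Kaplick\'y and S.~Schwarzacher, \emph{Campanato estimates for the generalized Stokes system}, arXiv:1211.3893.
\bibitem{DKr} L.~Diening and C.~Kreuzer, \emph{Linear convergence of an adaptive finite element method for the $p$-Laplacian equation}, SIAM J. Numer. Anal. 46 (2008).
\bibitem{DRS} L.~Diening, M.~R\r u\v zi\v cka and K.~Schumacher, \emph{A decomposition technique for John domains}, Ann. Acad. Sci. Fenn. Math. 35 (2010).
\bibitem{GR} A.~M. Garsia and E.~Rodemich, \emph{Monotonicity of certain functionals under rearrangement}, Ann. Inst. Fourier 24 (1974).
\bibitem{GP} F.~Giannetti and A.~Passarelli di Napoli, \emph{Sobolev regularity of the symmetric gradient of solutions to a class of $\phi$-Laplacian systems}, arXiv:2603.05555.
\bibitem{GN} J.~Guzm\'an and M.~Neilan, \emph{Inf-sup stable finite elements on barycentric refinements producing divergence-free approximations in arbitrary dimensions}, SIAM J. Numer. Anal. 56 (2018).
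\bibitem{LM} M.~Langer and V.~Maz'ya, \emph{On $L^p$-contractivity of semigroups generated by linear partial differential operators}, J. Funct. Anal. 164 (1999).
\bibitem{LS} D.~Li and Y.~Sire, \emph{Remarks on the Bernstein inequality for higher order operators and related results}, Trans. Amer. Math. Soc. 376 (2023).
\bibitem{MZ} J.~Marcinkiewicz and A.~Zygmund, \emph{Quelques in\'egalit\'es pour les op\'erations lin\'eaires}, Fund. Math. 32 (1939).
\bibitem{NW} J.~Naumann and J.~Wolf, \emph{Interior differentiability of weak solutions to the equations of stationary motion of a class of non-Newtonian fluids}, J. Math. Fluid Mech. 7 (2005).
\bibitem{OS} E.~Ot\'arola and A.~J. Salgado, \emph{On the analysis and approximation of some models of fluids over weighted spaces on convex polyhedra}, Numer. Math. 151 (2022).
\bibitem{Var} N.~Th. Varopoulos, \emph{Hardy--Littlewood theory for semigroups}, J. Funct. Anal. 63 (1985).
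\end{thebibliography}

\end{document}
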